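\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathptmx}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\G{{\mathbf G}}
\def\gm{{\mathbf G_{\mathrm m}}}
\def\Qb{{\overline{\mathbf Q}}}
\let\eps\varepsilon
\let\phi\varphi
\let\bar\overline
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Self-similar heights]{Self-similar heights and small points
of correspondences on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the construction of canonical heights. If a height
on a curve is multiplied by a constant $\lambda\neq1$ along some algebraic
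correspondence, then it is a multiple of the pull-back of the canonical
height of a rational map. We deduce a Bogomolov theorem for all
correspondences of unequal degrees on curves: the normalized height has
positive essential minimum, unless the correspondence comes from a rational
map or from an algebraic group. Both results rest on a classification of
the measures with continuous potentials that are rescaled by a
correspondence.

\medskip
\noindent\textsc{R\'esum\'e.}
Une hauteur sur une courbe qu'une correspondance alg\'ebrique multiplie par
une constante $\lambda\neq1$ provient de la hauteur canonique d'une fraction
rationnelle. On en d\'eduit un th\'eor\`eme de Bogomolov pour les
correspondances de degr\'es distincts sur les courbes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a curve over $\Qb$; curves are smooth, projective and connected.
A \emph{correspondence} on $X$ is a finite disjoint union $T$ of curves,
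with two finite morphisms $p_1,p_2\colon T\to X$. Their degrees $(a,b)$ form
its bidegree. For $x\in X$, we write $T(x)$ for the $a$ points of
$p_2(p_1^{-1}(x))$, counted with multiplicity.

By a \emph{height} on $X$ we mean a Weil height $h\colon X(\Qb)\to\R$
attached to a real divisor class of positive degree. An irreducible
correspondence is a \emph{similarity} of $h$, of \emph{ratio} $\lambda$, if
\[ h\circ p_2=\lambda\, h\circ p_1 \]
on $T(\Qb)$. Necessarily $\lambda=b/a$. The condition depends only on the
image of $T$ in $X\times X$, and we identify a similarity with the
normalization of its image. Every irreducible correspondence satisfies this
equation up to an error of lower order, but here no error is allowed.

The canonical height $\hat h_f$ of a rational map $f$ of degree $d\geq2$
(\cite{CS}) admits the graph of $f$ as a similarity of ratio $d$. The Weil
height also admits the curve $y^2=x^3$, of ratio $3/2$. This leads to the
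following question. \emph{Does every height that has a similarity of ratio
$\lambda\neq 1$ come from a rational map?} We show that it does, and we
determine its similarities.

\begin{theo}\label{th.heights}
Let $h$ be a height on $X$ which has a similarity of ratio different
from~$1$. There exist a non-constant morphism $u\colon X\to\P^1$ and a
rational map $f$ of degree at least $2$, both defined over $\Qb$, and a real
number $c>0$, such that
\[ h=c\,\hat h_f\circ u. \]
They can be chosen so that one of the following holds:
\begin{enumerate}
\item[a)] $f$ is the Chebyshev polynomial $z^2-2$ or a Latt\`es map;
\item[b)] the similarities of $h$ are exactly the irreducible components of
the curves $f^m(u(y))=f^n(u(x))$, for $m,n\geq0$.
\end{enumerate}
\end{theo}

In case a), $h$ comes from the Weil height or from a N\'eron--Tate height,
and its similarities come from torsion cosets
(Proposition~\ref{prop.affine}).

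The question arises in the study of small points. To a correspondence with
$a<b$ one attaches a \emph{normalized height} $h_T\geq0$, unique up to a
positive factor, such that
\begin{equation}\label{eq.normalized}
 \sum_{y\in T(x)}h_T(y)=b\,h_T(x);
\end{equation}
see Autissier \cite{Au} and Chambert-Loir \cite[\S4]{CL}. The
equidistribution theorem of \cite{CL} applies, at every place, to sequences
of distinct points whose normalized height tends to $0$. It is asserted
there that the height of $X$ itself vanishes, which would mean that such
sequences always exist. This assertion is incorrect (an example is given in
\S\ref{sec.bounds}), and the next theorem says exactly when they exist.

\begin{theo}\label{th.bogomolov}
Let $T$ be a correspondence on $X$ with $a<b$, not necessarily irreducible.
Exactly one of the following holds.
\begin{enumerate}
\item[1)] There is $\eps>0$ such that $h_T(x)\geq\eps$ for all but finitely
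many $x\in X(\Qb)$.
\item[2)] One has $h_T=c\,\hat h_f\circ u$ as in Theorem~\ref{th.heights},
and every component of $T$ is a similarity of this height.
\end{enumerate}
\end{theo}

The arithmetic Hodge index theorem reduces both statements to a problem at
one archimedean place. Let $k\subset\C$ be a countable algebraically closed
field, let $X$ be a curve over $k$, and let $\mu$ be a probability measure
on $X(\C)$ with continuous local potentials. A \emph{similarity} of $\mu$ is
an irreducible correspondence over $k$ with
$p_2^*\mu=\lambda\,p_1^*\mu$. We write $\mu_f$ for the equilibrium measure
of a rational map $f$.

\begin{theo}\label{th.measures}
Suppose that $\mu$ has a similarity of ratio different from $1$. Then
$\mu=u^*\mu_f/\deg u$, for a non-constant morphism $u\colon X\to\P^1$ and a
rational map $f$ of degree at least $2$, defined over $k$. They can be
chosen so that either $f$ is $z^2-2$ or a Latt\`es map, or the similarities
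of $\mu$ are exactly the components of the curves $f^m(u(y))=f^n(u(x))$.
\end{theo}

The main task is to construct $f$, since no single-valued map is given. The
similarities are the double cosets of a locally compact group $G$ of field
automorphisms, and a map $f$ amounts to a compact open subgroup of $G$ that
is strictly contained in one of its conjugates. When $\mu$ is nowhere
invariant under a holomorphic flow, we obtain such a subgroup from a
finiteness property of the local symmetries of $\mu$ (\S\ref{sec.rigid}).
Otherwise we show that the flow is algebraic
(\S\S\ref{sec.smooth}--\ref{sec.laminar}). This second case contains all
the correspondences of non-integral ratio $\lambda>1$.

\bigskip

When a rational map is given in advance, its local symmetries were studied
by Levin \cite{Le} and by Dujardin, Favre and Gauthier \cite{DFG}. The
curves carrying small points for a pair of such maps were classified by
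Ghioca, Nguyen and Ye \cite{GNY}, and the description of the similarities in
b) is of that type. For correspondences, Ingram \cite{In} defined canonical
heights of paths, and Bella\"{\i}che \cite{Be} determined when there are
infinitely many finite sets invariant in both directions.

Several of our tools come from elsewhere. The count of inverse branches
follows Briend--Duval \cite{BD} and Dinh \cite{Di}, and the $L^2$ estimate
is the one used in \cite{DKW}. Groups of field automorphisms are attached to
correspondences in \cite{Kr}. The group theory of \S\ref{sec.rigid} adapts
arguments of Willis \cite{Wi} and of Caprace, Cornulier, Monod and Tessera
\cite{CCMT}. In \S\ref{sec.laminar} we use theorems of Trofimov \cite{Tr}
and Ritt \cite{Ri}, and we adapt Engstrom's lattice argument \cite{En} and
Pakovich's genus estimate \cite{Pa}.

The results are confined to curves. They say nothing about heights all of
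whose similarities have ratio $1$, and they give no lower bound for $\eps$
that is uniform in $T$.

\section{Construction of heights and measures}

\subsection{Normalized heights}
Let $T$ be a correspondence over $\Qb$ with $a<b$, and put $\lambda=b/a$.
The operator $T^*=(p_1)_*p_2^*$ has norm at most $\sqrt{ab}<b$ on
holomorphic $1$-forms. So $T^*-b$ is an isogeny of the Jacobian, and there
is an ample line bundle $L$ with $T^*L\simeq L^b$. By Tate's limit process,
$L$ carries a semipositive adelic metric for which this isomorphism is an
isometry \cite[\S4]{CL}. The height $h_T=h_{\bar L}$ satisfies
\eqref{eq.normalized}. Its average over $T^n(x)$ is $\lambda^nh_T(x)$. Since
$h_T$ is bounded below, it follows that $h_T\geq0$.

\begin{lemm}\label{lem.unique}
Every height satisfying \eqref{eq.normalized} is a multiple of $h_T$. In
particular, two heights with a common similarity of ratio $\lambda>1$ are
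proportional.
\end{lemm}
\begin{proof}
Scale the height $h$ so that it has the same degree as $h_T$. Then
$|h-h_T|\leq C(1+h_T)^{1/2}$, by N\'eron's estimate for heights of degree
zero. Averaging over $T^n(x)$ and using concavity, we get
\[ \lambda^n|h(x)-h_T(x)|\leq C(1+\lambda^nh_T(x))^{1/2}. \]
Let $n$ tend to infinity.
\end{proof}

\subsection{Link with intersection theory}
We use two known results on a curve. First, let $\bar N$ be ample and
semipositive, with $h_{\bar N}\geq0$. By Zhang's inequalities \cite{Zh}, one
has $\bar N^2\geq0$, with equality if and only if $h_{\bar N}$ tends to $0$
along some sequence of distinct points. Second, let $\bar M$ be integrable
of degree $0$. By the Hodge index theorem \cite{YZ}, one has $\bar M^2\leq0$,
with equality only if a positive multiple of $\bar M$ comes from the base
field. In that case $h_{\bar M}$ is constant and the curvature of $\bar M$
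vanishes at every place.

Fix an embedding $\Qb\subset\C$, and let $\mu_T=c_1(\bar L)/\deg L$ on
$X(\C)$. This probability measure has continuous potentials.

\begin{prop}\label{prop.hodge}
The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\bar L^2=0$;
\item[(ii)] $h_T$ tends to $0$ along some sequence of distinct points;
\item[(iii)] every component of $T$ is a similarity of $h_T$.
\end{enumerate}
When they hold, every similarity of $h_T$ is a similarity of $\mu_T$.
\end{prop}
\begin{proof}
Conditions (i) and (ii) are equivalent by Zhang's inequalities. Assume
(iii). Some component has ratio greater than $1$. A backward path along it,
starting from a point of positive height, gives (ii).

Assume (i). Let $T'$ be an irreducible correspondence, of bidegree
$(a',b')$, on which $h_T\circ p_1+h_T\circ p_2$ tends to $0$ along a sequence
of distinct points. On $T'$ we have $(p_1^*\bar L+p_2^*\bar L)^2=0$ and
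$(p_i^*\bar L)^2=0$, hence $p_1^*\bar L\cdot p_2^*\bar L=0$. So
$\bar M=a'p_2^*\bar L-b'p_1^*\bar L$ has degree $0$ and square $0$. Its
height is constant, hence zero, and its curvature vanishes. Thus $T'$ is a
similarity of $h_T$ and of $\mu_T$. By (ii), this applies to every
similarity of $h_T$. It also applies to every component of $T$, because
$0\leq h_T(y)\leq b\,h_T(x)$ for $y\in T(x)$.
\end{proof}

\section{The similarities of a measure}\label{sec.sim}

Until the end of \S\ref{sec.laminar}, we work under the hypotheses of
Theorem~\ref{th.measures}. Let $J$ be the support of $\mu$. Since $\mu$ has
no atoms, $J$ has no isolated points, and the countable set $X(k)$ is
negligible. We fix a conformal metric on $X(\C)$, with balls $B(x,r)$ and
area form $\omega_0$ of total mass $1$.

If $\mu=dd^cv$ locally, then $\phi^*\mu=dd^c(v\circ\phi)$ for a holomorphic
map $\phi$. So $\phi^*\mu$ depends continuously on $\phi$, for locally
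uniform convergence. It equals $\int\sum_{\phi(z)=x}\delta_z\,d\mu(x)$ when
$\phi$ is not constant.

\subsection{The group}
Let $K=k(X)$, let $\Omega$ be an algebraic closure of $K$, and let
$U=\Gal(\Omega/K)$. The group $\Aut(\Omega/k)$ is locally compact, with $U$
as a compact open subgroup. Each compact open subgroup $W$ is the Galois
group of $\Omega$ over the function field $\Omega^W$ of a curve $X_W$
\cite[\S6.3]{Sh}.

For $g\in\Aut(\Omega/k)$, let $C_g$ be the curve with function field
$K\cdot g(K)$. It is a correspondence on $X$, with $p_1$ given by the
inclusion of $K$ and $p_2$ given by $g$. This identifies the double cosets
$UgU$ with the irreducible curves in $X\times X$ that dominate both factors.
The components of the composite of $C_g$ and $C_{g'}$ are the curves
$C_{gwg'}$, for $w\in U$. A \emph{branch} of $C_g$ is a holomorphic map whose
graph lies in the image of $C_g$.

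The elements $g$ for which $C_g$ is a similarity of $\mu$ therefore form an
open subgroup $G$. The ratio is a homomorphism $\lambda\colon G\to\Q_{>0}$;
let $G_0$ be its kernel. The bidegree of $C_g$ consists of the indices of
$U\cap gUg^{-1}$ in $U$ and in $gUg^{-1}$. Hence $W\mapsto gWg^{-1}$
multiplies Haar measure by $\lambda(g)$.

Fix $\theta\in G$ with $\lambda=\lambda(\theta)>1$. We put $T=C_\theta$ and
write $(a,b)$ for its bidegree. Since $\theta$ normalizes the open subgroup
$G_0$, this subgroup is not compact.

Let $W\subset G$ be compact and open, and let $N\subset W\cap U$ be open and
normal in $W$. The normalized pull-back of $\mu$ to $X_N$ is invariant under
$W/N$, so it descends to a probability measure $\mu_W$ on $X_W$, with
continuous potentials. All the pairs $(X_W,\mu_W)$ define the same group
$G$.

\subsection{Inverse branches}

\begin{lemm}\label{lem.normal}
The holomorphic maps $\phi$ from a disc to $X(\C)$ such that $\phi^*\mu$ has
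mass at most $1/2$ form a normal family.
\end{lemm}
\begin{proof}
Otherwise Zalcman's lemma gives a non-constant map $\phi\colon\C\to X(\C)$
with the same bound on the mass. It omits at most two points, so the mass is
at least $1$.
\end{proof}

We shall use the following consequence. Suppose that the mass of
$\phi_j^*\mu$ tends to $0$, and that each $\phi_j$ sends some point of a
fixed compact subset of the disc into $J$. Then the images of compact sets
have diameter tending to $0$. Indeed, the image of a non-constant limit would
be an open set meeting $J$, and would have positive measure.

An \emph{inverse branch of order $j$} on a disc $D\subset X(\C)$ is a
sequence of holomorphic maps $t_1,\dots,t_j\colon D\to T(\C)$ with
$p_2t_i=\phi_{i-1}$, where $\phi_0=\mathrm{id}$ and $\phi_i=p_1t_i$. Then
$\phi_j^*\mu=\lambda^{-j}\mu$. We call it \emph{regular} if
$\phi_0(D),\dots,\phi_{j-1}(D)$ contain no critical value of $p_2$.

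\begin{lemm}\label{lem.count}
For every $\eps>0$ there is a finite set $\Sigma_\eps$ such that every disc
disjoint from $\Sigma_\eps$ has at least $(1-\eps)b^j$ regular inverse
branches of order $j$, for all $j$.
\end{lemm}
\begin{proof}
Let $c$ be the number of critical values of $p_2$. A regular branch of order
$j$ has $b$ regular extensions, unless $\phi_j(z)$ is a critical value for
some $z\in D$. In that case $(t_j(z),\dots,t_1(z))$ is a forward path from a
critical value to $z$. There are at most $ca^j$ such paths, and each lies on
at most one regular branch, by uniqueness of lifts. Let $\Sigma_\eps$ be the
set of endpoints of these paths for $j<j_0$. The proportion of branches lost
is at most $c\sum_{j\geq j_0}\lambda^{-j}$, which is less than $\eps$ for
large $j_0$.
\end{proof}

A \emph{random backward path} is defined as follows. Choose $x_0$ with law
$\mu$, then $t_j$ uniformly in $p_2^{-1}(x_{j-1})$, and put $x_j=p_1(t_j)$.
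Since $p_2^*\mu/b=p_1^*\mu/a$, this process is stationary. For the same
reason, its first $n$ steps, read in reverse, form a random forward path:
the starting point has law $\mu$, and each step is uniform in a fibre of
$p_1$.

\begin{lemm}\label{lem.injective}
For almost every backward path there is $r>0$ such that all the inverse
branches $\phi_j$ along the path are defined and injective on $B(x_0,r)$.
\end{lemm}
\begin{proof}
Take discs $x_0\in D'\Subset D$ disjoint from $\Sigma_\eps$. Given $x_0$,
the path follows regular branches of all orders with probability at least
$1-\eps$. We work on this event.

The sum of $\int_D\phi_j^*\omega_0$ over the regular branches of order $j$
is at most $a^j$, and each branch has probability $b^{-j}$. By
Borel--Cantelli, almost surely $\int_D\phi_j^*\omega_0\leq\lambda^{-j/2}$ for
large $j$. By Lemma~\ref{lem.normal}, the image of any compact subset of $D$
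eventually lies in a coordinate chart. Cauchy's estimate then shows that
$\phi_j(D')$ has diameter $O(\lambda^{-j/4})$.

Let $\delta_j$ be the distance from $x_j$ to the critical values of $p_1$
and $p_2$. Since $\mu$ has bounded potentials, $\log\delta_0$ is integrable.
By stationarity, $\log\delta_j=o(j)$ almost surely. The one-step branch
sending $x_j$ to $x_{j+1}$ is injective on a ball of radius
$c\min(\delta_j,\delta_{j+1})^b$. So it is injective on $\phi_j(D')$ for all
$j$ beyond some $j_0$. Finally, $\phi_{j_0}$ is injective near $x_0$, and
$\eps$ is arbitrary.
\end{proof}

By Poincar\'e recurrence, almost every path returns arbitrarily close to
$x_0$. Then some $\phi_j$ maps $B(x_0,r/2)$ injectively into a much smaller
ball around $x_0$. It has a fixed point in $J$, with multiplier $1/\rho$ and
$1<|\rho|<\infty$. We call the points obtained in this way \emph{repelling};
they are dense in $J$. In the linearizing coordinate at such a point, $\mu$
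extends to a measure $\nu$ on $\C$ with
\begin{equation}\label{eq.scaling}
 \nu(\rho A)=\lambda^j\nu(A)\qquad\text{for all Borel sets $A$.}
\end{equation}

\begin{lemm}\label{lem.minimal}
Let $O$ be an open set meeting $J$. For every $y\in J$ there are $x\in O$
and $g\in G$ such that $(x,y)$ lies on $C_g$.
\end{lemm}
\begin{proof}
The set $E$ of points of $J$ for which this fails is closed and disjoint
from $O$. It satisfies $p_1^{-1}(E)=p_2^{-1}(E)$.

We first show that $E$ is finite. Let $\psi\geq0$ be smooth, with compact
support in $O$ and $\int\psi\,d\mu>0$. Put $\Lambda=b^{-1}(p_2)_*p_1^*$. By
Cauchy--Schwarz, $\|d\Lambda^j\psi\|_{L^2}^2\leq\lambda^{-j}\|d\psi\|_{L^2}^2$.
Write $\mu=\omega_0+dd^cv$. Then
\begin{equation}\label{eq.limit}
 b^{-j}(T^*)^j\omega_0=\mu-dd^c\big(b^{-j}(T^*)^jv\big)\longrightarrow\mu,
\end{equation}
because $|b^{-j}(T^*)^jv|\leq\lambda^{-j}\sup|v|$. So the mean of
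$\Lambda^j\psi$ tends to $\int\psi\,d\mu$. By Poincar\'e's inequality,
$\Lambda^j\psi$ tends to this constant in $L^2$.

Choose $\eps$ with $\eps\sup\psi<\int\psi\,d\mu$, and suppose that
$y\in E\setminus\Sigma_\eps$. The regular inverse branches near $y$ send $y$
into $E$, and their images shrink. So they eventually miss the support of
$\psi$, and $\Lambda^j\psi\leq\eps\sup\psi$ on a fixed disc around $y$. This
is a contradiction. Hence $E\subset\Sigma_\eps$.

Now view each $t\in p_1^{-1}(E)$ as an edge from $x=p_1(t)$ to $y=p_2(t)$,
with ramification indices $e_1(t)$ and $e_2(t)$. In a local coordinate $z$
centred at $x\in E$, put
\[ N_x(s)=\int\log^+(e^{-s}/|z|)\,d\mu(z) \]
for large $s$. This function is finite, positive and non-increasing.
Computing the same integral on $T$ near $t$, and using
$p_2^*\mu=\lambda p_1^*\mu$, we find a constant $C$ such that
\[ N_y\big(s\,e_2(t)/e_1(t)-C\big)\geq\lambda N_x(s). \]
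Since $\lambda>1$, the product of the ratios $e_2/e_1$ along any directed
cycle is therefore at most $1$.

Let $w(y)$ be the supremum of this product over the directed paths ending at
$y$, including the empty path. It is finite, and
$e_2(t)/w(y)\leq e_1(t)/w(x)$ for every edge. Summing over the edges gives
$b\sum_{E}1/w\leq a\sum_{E}1/w$. As $a<b$, the set $E$ is empty.
\end{proof}

Formula \eqref{eq.limit} also shows that $\mu$ is the only probability
measure with continuous potentials that has $T$ as a similarity.

\subsection{Affine measures}
Let $\G$ be $\gm$ or an elliptic curve over $k$, written additively, and let
$\omega_\G$ be a non-zero invariant form. On the projective model of $\G$,
let $m_\G$ be the Haar probability measure of the maximal compact subgroup.
If $k=\Qb$, let $\hat h$ be the Weil or N\'eron--Tate height. The quotient
by the finite group $\Aut(\G)$ of group automorphisms is a map $\pi$ to
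$\P^1$. Doubling descends to a rational map $f$, which is $z^2-2$ or a
Latt\`es map. The measure $\pi^*\mu_f$ is a multiple of $m_\G$, and
$\hat h_f\circ\pi$ is a multiple of $\hat h$.

We say that $\mu$ is \emph{affine} if there is such a group $\G$, and a
non-constant point $\xi\in\G(\Omega)$, such that every $g\in G$ multiplies
the differential $\xi^*\omega_\G$ by a constant $\rho_g$.

\begin{prop}\label{prop.affine}
Suppose that $\mu$ is affine. Then $\mu=u^*\mu_f/\deg u$ for some
$u\colon X\to\P^1$ and some $f$ as above.

Suppose moreover that $k=\Qb$, that $h$ is a height with $T$ as a
similarity, and that all similarities of $h$ are similarities of $\mu$. Then
we may also arrange that $h=c\,\hat h_f\circ u$, and that $u\times u$ maps
each similarity of $h$ onto the image of a torsion coset of $\G^2$.
\end{prop}
\begin{proof}
After an isogeny, we may assume that $\End(\G)$ is a maximal order. For each
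$g\in G$ there is a relation
\begin{equation}\label{eq.coset}
 n\cdot g\xi=m\cdot\xi+c_g,\qquad n\geq1,\quad m\in\End(\G),\quad c_g\in\G(k),
\end{equation}
with $\rho_g=m/n$. For $\gm$, this follows by taking residues. For an
elliptic curve, the image of $(\xi,g\xi)$ in $\G^2$ is a curve on which an
invariant form vanishes, so it is a coset. Comparing degrees, we get
$\lambda(g)=|\rho_g|$ in the first case and $\lambda(g)=|\rho_g|^2$ in the
second.

In particular $\rho_\theta\neq1$, so we can translate $\xi$ to make
$c_\theta=0$. Let $N\subset U$ be an open normal subgroup fixing $\xi$. On
$X_N$, the correspondence defined by $\theta$ is a similarity of
$\xi^*m_\G$ and of $\hat h\circ\xi$. By uniqueness, these are proportional
to the pull-backs of $\mu$ and of $h$.

For $w\in U$, the constant $\rho_w$ is a root of unity, hence lies in
$\Aut(\G)$. So $w\xi=\rho_w\xi+c'_w$, with $c'_w\in\G(k)$. As $w$ preserves
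the pull-backs of $\mu$ and $h$, translation by $c'_w$ preserves $m_\G$ and
$\hat h$. Put
\[ \xi'=\sum_{w\in U/N}\rho_w^{-1}\cdot w\xi=[U:N]\,\xi+c'. \]
Translation by $c'$ also preserves $m_\G$ and $\hat h$, and
$w\xi'=\rho_w\xi'$ for $w\in U$. Hence $u=\pi(\xi')$ lies in $K$, and it
gives the required formulas for $\mu$ and $h$. Finally, write
\eqref{eq.coset} for $\xi'$. If $C_g$ is a similarity of $h$, then
$\hat h(mx+c_g)$ is proportional to $\hat h(x)$, so $c_g$ is torsion.
\end{proof}

\subsection{Three cases}
We call $\mu$ \emph{smooth} if it has a continuous positive density on some
non-empty open set. Suppose that it is not smooth. We call it \emph{laminar}
if, near some point of $J$, it is invariant under the real flow of a
non-vanishing holomorphic vector field. Otherwise we call it \emph{rigid}.
These properties are unchanged when $\mu$ is replaced by $\mu_W$.

Theorem~\ref{th.measures} follows from Proposition~\ref{prop.affine} and
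Propositions \ref{prop.rigid}, \ref{prop.smooth} and~\ref{prop.laminar}.

\section{Classification: the case of a rigid measure}\label{sec.rigid}

\begin{prop}\label{prop.rigid}
If $\mu$ is rigid, there are $u$ and $f$ such that $\mu=u^*\mu_f/\deg u$ and
the similarities of $\mu$ are exactly the components of the curves
$f^m(u(y))=f^n(u(x))$.
\end{prop}

The proof uses three lemmas, in which $\mu$ is assumed to be rigid. The
first is an analogue of Levin's finiteness theorem \cite{Le}.

\begin{lemm}\label{lem.finite}
If a disc $D$ meets $J$, only finitely many holomorphic maps
$\phi\colon D\to X(\C)$ satisfy $\phi^*\mu=\mu$.
\end{lemm}
\begin{proof}
Otherwise, by Lemma~\ref{lem.normal}, a sequence of such maps $\phi_j\neq\phi$
converges to a map $\phi$ with $\phi^*\mu=\mu$. Choose a repelling point in
$D$ at which $\phi'\neq0$, and use its linearizing coordinate. The maps
$\psi_j=\phi^{-1}\phi_j$ preserve $\nu$ on a fixed disc around $0$. They
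tend to the identity and differ from it.

Suppose that $\psi_j(0)\neq0$ infinitely often. Choose $n_j$ with
$1\leq|\rho^{n_j}\psi_j(0)|<|\rho|$. By \eqref{eq.scaling}, the maps
$\rho^{n_j}\psi_j(\rho^{-n_j}z)$ preserve $\nu$. A subsequence converges on
$\C$ to a non-trivial translation. The group of translations preserving
$\nu$ is closed and stable under division by $\rho$. So it contains a real
line, which contradicts rigidity.

We may thus assume that $\psi_j(0)=0$ for all $j$. Letting $n\to\infty$ in
$\rho^n\psi_j(\rho^{-n}z)$, we see that multiplication by $\psi_j'(0)$
preserves $\nu$. Since $0$ lies in the support and is not an atom,
$|\psi_j'(0)|=1$. If $\psi_j'(0)\neq1$ infinitely often, then $\nu$ is
invariant under all rotations, which again contradicts rigidity.

Otherwise some $\psi_j$ is parabolic. By the Leau--Fatou flower theorem, a
punctured neighbourhood of $0$ is covered by open sets on which the iterates
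of $\psi_j$, or those of $\psi_j^{-1}$, tend uniformly to $0$. These sets
have measure zero. So $0$ is isolated in $J$, a contradiction.
\end{proof}

Let $\sigma$ be the automorphism $g\mapsto\theta^{-1}g\theta$ of $G_0$.

\begin{lemm}\label{lem.compacting}
There is a compact set $\mathcal K\subset G_0$ such that, for every compact
set $A\subset G_0$, one has $\sigma^n(A)\subset\mathcal K$ for all large $n$.
\end{lemm}
\begin{proof}
The statement concerns only $G$, so we may replace $X$ by a cover. Put
$K_m=K\cdot\theta K\cdots\theta^mK$. The degrees $[K_{m+1}:K_m]$ are
non-increasing. After replacing $K$ by $K_m$ for a large $m$, they are all
equal to $a$. Then $U$ permutes transitively the $a^n$ forward paths of
length $n$ that start at the generic point.

Let $g\in G_0$. Choose a point $(x,y)$ of $C_g$ at random, for the
normalized measure $p_1^*\mu=p_2^*\mu$. Choose independent random forward
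paths of length $n$, from $x$ to a point $x'$ and from $y$ to a point $y'$.
Almost surely, $(x',y')$ lies on a unique irreducible curve defined over
$k$. By transitivity, this curve has the law of $C_{\sigma^n(\gamma)}$, where
$\gamma$ is distributed in $UgU$ according to Haar measure.

By Lemma~\ref{lem.injective}, there is $r>0$, independent of $g$ and $n$,
with the following property. With probability at least $5/6$, the two inverse
branches $\phi\colon x'\mapsto x$ and $\psi\colon y'\mapsto y$ are defined
and injective on the balls of radius $2r$. There is also $\delta>0$,
depending on $g$, such that the branch $\hat g$ of $C_g$ through $(x,y)$ is
defined and injective on $B(x,\delta)$ with probability at least $11/12$.
Consider the intersection of these events, which has probability at least
$3/4$.

For $n\geq n_0(g)$, Lemma~\ref{lem.normal} shows that
$\phi_1=\hat g\circ\phi$ is defined and injective on $B(x',r)$. It also
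shows that $\phi_1(B(x',r))$ and $\psi(B(y',r))$ lie in a small chart around
$y$. Both maps pull $\mu$ back to $\lambda^{-n}\mu$. Put
$M=|\phi_1'(x')|/|\psi'(y')|$. If $M$ is large, Koebe's theorems give
\[ \psi\big(B(y',r/2)\big)\subset\phi_1\big(B(x',Cr/M)\big),\quad
 \text{hence}\quad \mu\big(B(y',r/2)\big)\leq\mu\big(B(x',Cr/M)\big). \]
The left side is bounded below, uniformly for $y'\in J$. The right side
tends uniformly to $0$ as $M\to\infty$. So $M$ is bounded independently of
$g$ and $n$.

By Koebe's theorems again, $\psi^{-1}\phi_1$ is defined on $B(x',r')$, for
some $r'>0$ independent of $g$ and $n$. It preserves $\mu$, and it is a
branch of the curve through $(x',y')$. Cover $J$ by finitely many balls of
radius $r'/2$ centred on $J$, and apply Lemma~\ref{lem.finite} to each. We
obtain a finite union $\mathcal K_0$ of double cosets, independent of $g$,
with this property: for $n\geq n_0(g)$, at least $3/4$ of $UgU$ is sent into
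$\mathcal K_0$ by $\sigma^n$.

Now let $\gamma\in UgU$ be arbitrary, and let $n\geq\max(n_0(g),n_0(1))$.
Choose $w,w'\in U$ independently at random. Each of $w$, $w'$ and
$w\gamma w'$ is sent into $\mathcal K_0$ with probability at least $3/4$. So
all three are, for some choice. Hence
$\sigma^n(\gamma)\in\mathcal K=\mathcal K_0^{-1}\mathcal K_0\mathcal K_0^{-1}$.
This proves the lemma, since a compact set meets finitely many double
cosets.
\end{proof}

\begin{lemm}\label{lem.subgroup}
There is a compact open subgroup $W\supset U$ such that $\sigma(W)\subset W$
and $G_0=\bigcup_{n\geq0}\sigma^{-n}(W)$.
\end{lemm}
\begin{proof}
Let $H=\bigcap_n\overline{\bigcup_{m\geq n}\sigma^m(\mathcal K)}$. This set
is compact, contains $1$, and satisfies $\sigma(H)=H$. For every compact set
$A$, the sets $\sigma^n(A)$ eventually lie in any given neighbourhood of
$H$. Taking $A=HH^{-1}$, which is invariant under $\sigma$, shows that $H$
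is a subgroup.

The group $U'=\bigcap_{\gamma\in H}\gamma U\gamma^{-1}$ is open, so
$W_1=HU'$ is a compact open subgroup containing $H$. We have
$\sigma^n(W_1)\subset W_1$ for large $n$. Therefore
$W_2=\bigcap_{n\geq0}\sigma^{-n}(W_1)$ is a finite intersection. It is open,
contains $H$, and satisfies $\sigma(W_2)\subset W_2$. Every compact set lies
in some $\sigma^{-n}(W_2)$. Take $W=\sigma^{-n}(W_2)$ with $n$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.rigid}]
Let $Y=X_W$, and let $u\colon X\to Y$ be the natural map. Since
$W\subset\theta W\theta^{-1}$, the automorphism $\theta$ maps $k(Y)$ into
itself. It thus defines $f\colon Y\to Y$, of degree
$[\theta W\theta^{-1}:W]=\lambda$, with $f^*\mu_W=\lambda\mu_W$. So $Y$ has
genus at most $1$, and $\mu_W$ is the equilibrium measure of $f$. In genus
$1$ this measure is smooth. Hence $Y\simeq\P^1$.

In particular $\lambda(\theta)$ is an integer, for every $\theta\in G$ with
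$\lambda(\theta)>1$. So the group $\lambda(G)$ is cyclic, and we may choose
$\theta$ so that $\lambda(\theta)$ generates it. By
Lemma~\ref{lem.subgroup}, each $g\in G$ then lies in $\theta^nW\theta^{-m}$
for some $m,n\geq0$. Thus $g\theta^m=\theta^n$ on $k(Y)$, which says that
$f^m\circ u\circ p_2=f^n\circ u\circ p_1$ on $C_g$. Conversely, the
components of these curves are similarities of $u^*\mu_f$.
\end{proof}

\section{Classification: the case of a smooth measure}\label{sec.smooth}

\begin{prop}\label{prop.smooth}
If $\mu$ is smooth, it is affine.
\end{prop}
\begin{proof}
Choose a repelling point near which the density is continuous and positive.
By \eqref{eq.scaling}, the density of $\nu$ is constant. So
Lemma~\ref{lem.minimal} gives, for each $y\in J$, a non-constant germ
$q\colon(\C,0)\to(X(\C),y)$ with $q^*\mu=|d\psi|^2$, where $\psi$ is
holomorphic and non-constant. Hence $J=X(\C)$, and $\mu$ is the area form of
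a flat metric with finitely many cone points. The cone angles lie in
$2\pi\Q$. The cone points come from ramification points of curves $C_g$, so
they lie in $X(k)$.

Let $\chi$ be the rotational holonomy of this metric. Some power $\chi^N$
extends over the cone points and defines a class in $H^1(X(\C),\R/\Z)$. This
class is killed by $p_1^*-p_2^*$. On real harmonic forms, $p_1^*$ and $p_2^*$
multiply squared norms by $a$ and $b$, so $p_1^*-p_2^*$ is injective. Its
kernel on $H^1(X(\C),\R/\Z)$ is therefore finite, and $\chi$ has finite
order.

Let $C\to X$ be the cyclic cover defined by $\chi$; it is defined over $k$.
On $C$, the pull-back of $\mu$ is $|\omega|^2$ for a holomorphic form
$\omega$. Along any similarity, the function $p_2^*\omega/p_1^*\omega$ has
constant modulus, so it is constant. Let $T'$ be the correspondence on $C$
defined by $\theta$, and let $\rho$ be this constant for $T'$. Then
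$|\rho|^2=\lambda$.

Let $A$ be the quotient of the Jacobian of $C$ by the largest abelian
subvariety on which $\omega$ vanishes. It is defined over $k$. We have a map
$\xi\colon C\to A$ with $\omega=\xi^*\omega_A$, and $\omega_A$ vanishes on
no abelian subvariety of positive dimension. It remains to show that
$\dim A=1$.

The differences of points of the image of $T'$ generate an abelian
subvariety of $A^2$, on which
$\mathrm{pr}_2^*\omega_A=\rho\,\mathrm{pr}_1^*\omega_A$. Both of its
projections are therefore isogenies. So there are an integer $n\geq1$ and an
isogeny $\psi$ of $A$ such that $\psi^*\omega_A=n\rho\,\omega_A$, and such
that $n\,\xi p_2-\psi\,\xi p_1$ is constant. Hence $\psi\xi(C)$ is a
translate of $n\xi(C)$. By induction, $\psi^j\xi(C)$ is a translate of
$n^j\xi(C)$ for all $j$.

Let $d_j$ and $d'_j$ be the degrees of $C$ over these two curves.
Integrating $|\omega_A|^2$ gives $d_j/d'_j=|\rho|^{2j}=\lambda^j$. Suppose
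that $\dim A\geq2$. Since the curves generate $A$, their geometric genus is
at least $2$. Then $d_j$ is bounded, by Hurwitz's formula. This is a
contradiction.
\end{proof}

\section{Classification: the case of a laminar measure}\label{sec.laminar}

\begin{prop}\label{prop.laminar}
If $\mu$ is laminar, it is affine.
\end{prop}

In this section $\mu$ is laminar. Call a holomorphic coordinate $z$
\emph{flat} if $\mu$ is locally invariant under the real translations of
$z$. By hypothesis there is such a coordinate on a disc $O$ meeting $J$. We
identify $O$ with a round disc in $\C$.

\subsection{Uniqueness of the flow}

\begin{lemm}\label{lem.field}
In a flat coordinate near a point of $J$, a holomorphic vector field whose
real flow preserves $\mu$ is a real constant. Hence a biholomorphic germ
between points of $J$ that rescales $\mu$ has the form
$z\mapsto\alpha z+\beta$, with $\alpha\in\R^*$, in flat coordinates.
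\end{lemm}
\begin{proof}
If the field were not real at some point of $J$, two transverse flows would
preserve $\mu$ near that point, and $\mu$ would be smooth. So the field is
real on $J$, which is locally a union of horizontal segments. If the segment
through our point is not isolated, the imaginary part of the field vanishes
identically, and the field is constant. If it is isolated, $\mu$ is a
multiple of length on it. The field is then constant on the segment, hence
everywhere. For the last assertion, pull back $\partial/\partial z$.
\end{proof}

\begin{lemm}\label{lem.auto}
Suppose that, for some compact open subgroup $N\subset G$, infinitely many
$k$-automorphisms of $X_N$ preserve $\mu_N$. Then $\mu$ is affine.
\end{lemm}
\begin{proof}
The genus of $X_N$ is at most $1$. By Lemma~\ref{lem.normal}, the
automorphisms of $X_N(\C)$ that preserve $\mu_N$ form a compact Lie group.
By Lemma~\ref{lem.field}, its identity component is a circle. This circle
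contains infinitely many $k$-automorphisms. So $X_N$ is, over $k$, the
projective model of a group $\G$ on which the circle acts by translations.
The primitives of a suitable multiple of $\omega_\G$ are flat coordinates.
By Lemma~\ref{lem.field}, every $g\in G$ multiplies $\omega_\G$ by a
constant.
\end{proof}

\subsection{Translations}
We show that, modulo $U$, the group $G_0$ consists of finitely many cosets
of a group of real translations.

\begin{lemm}\label{lem.translations}
There are a subgroup $P\subset\R$ and a homomorphism $t\mapsto\tau_t$ from
$P$ to $G_0$ such that:
\begin{enumerate}
\item[a)] $P$ has finitely many orbits on $G_0/U$;
\item[b)] for every compact open subgroup $W\subset G_0$, the group
$P_W=\{t\in P:\tau_t\in W\}$ is discrete in $\R$.
\end{enumerate}
\end{lemm}
\begin{proof}
By Lemma~\ref{lem.minimal} and compactness, there are finitely many discs
$\Delta_i$ centred at $0\in\C$, with holomorphic maps
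\[ \psi_i\colon\Delta_i\to O,\quad\psi_i(w)=z_i+w^{e_i},\qquad
   q_i\colon\Delta_i\to X(\C), \]
with the following properties. The pair $(\psi_i,q_i)$ is a chart of a
similarity, so that $q_i^*\mu=c_i\psi_i^*\mu$. The disc
$O_i=\psi_i(\Delta_i)$ is relatively compact in $O$. The sets
$q_i(\frac12\Delta_i)$ cover $J$.

Fix $z_*\in O\cap J$ outside $X(k)$. Let $\hat g$ be a branch at $z_*$ of a
curve $C_g$, with $g\in G_0$. Write $\hat g(z_*)=q_i(w_*)$ with
$w_*\in\frac12\Delta_i$. This point is not in $X(k)$, so $q_i$ and $\psi_i$
are unramified at $w_*$. By Lemma~\ref{lem.field},
\[ \Gamma=\psi_i\circ q_i^{-1}\circ\hat g\quad\text{is of the form}\quad
   \Gamma(z)=\alpha z+\beta,\qquad\alpha\in\R^*. \]
Consider the component through $(z_*,w_*)$ of the curve $\Gamma(z)=\psi_i(w)$
in $O\times\Delta_i$. It projects onto the convex set
$O\cap\Gamma^{-1}(O_i)$. By analytic continuation, $(z,q_i(w))$ lies on
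$C_g$ all along it. Hence
\begin{equation}\label{eq.Gamma}
 c_i\,\Gamma^*\mu=\mu\qquad\text{on }O\cap\Gamma^{-1}(O_i).
\end{equation}

There is $r>0$, independent of $\hat g$, such that the discs of radius $r$
around $z_*$ and $\Gamma(z_*)$ lie in $O$ and $O_i$ respectively. Both
centres lie in $J$, so the measures of these discs are bounded below. Small
discs have uniformly small measure. Therefore \eqref{eq.Gamma} bounds
$|\alpha|$ above and below, and the maps $\Gamma$ lie in a compact set of
affine maps.

We claim that $(i,\alpha,\im\beta)$ takes finitely many values. Otherwise
there is a convergent sequence $\Gamma_j$ with the same $i$ and with
distinct pairs $(\alpha,\im\beta)$. The maps $\Gamma_j^{-1}\Gamma_{j+1}$
preserve $\mu$ on a fixed disc around $z_*$, and they tend to the identity.
After composition with small real translations, they are non-trivial
elements of the Lie group of maps $z\mapsto\alpha z+\sqrt{-1}\,y$, where
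$\alpha>0$ and $y\in\R$. Along a subsequence, suitable powers of them
converge to a non-trivial one-parameter subgroup. This subgroup preserves
$\mu$ near $z_*$, and its generator is not a real constant. This contradicts
Lemma~\ref{lem.field}.

Choose a disc $O'\subset O$ around $z_*$ which every $\Gamma$ maps into the
corresponding $O_i$. Choose a horizontal line $\ell$ meeting $O'$, such that
the segment $I=\ell\cap O'$ contains no point of $X(k)$, and such that no
line $\Gamma(\ell)$ contains the corresponding $z_i$. Only countably many
lines are excluded.

The branches along $I$ of the curves $C_g$, for $g\in G_0$, are in bijection
with $G_0/U$. Each of them can be continued to $z_*$ inside $O'$. It is
therefore of the form
\[ z\mapsto q_i\big((\Gamma(z)-z_i)^{1/e_i}\big), \]
for one of the $e_i$ determinations of the root along the line
$\Gamma(\ell)$. Sort these branches according to $(i,\alpha,\im\beta)$, to
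this determination, and to the position of $\re\beta$ in a fine finite
partition. There are finitely many classes. Two branches in the same class
satisfy
\begin{equation}\label{eq.shift}
 \hat g(z)=\hat g'(z+t),\qquad t\in\R,\quad|t|<|I|/3.
\end{equation}
Then $z\mapsto z+t$ is itself a branch of a curve $C_{g''}$, with
$g''\in G_0$. Let $P$ be the group generated by these numbers $t$. It is
non-zero, because $G_0/U$ is infinite.

Let $\chi\colon O\to X(\C)$ be the inclusion. For such a $t\neq0$, the
algebraic relation between $\chi(z)$ and $\chi(z+t)$ continues $\chi$
analytically from $I$ along the whole of $\ell$. Indeed, the values obtained
never lie in $X(k)$, so no branch point is met. For the same reason, every
finite cover of $X$ over $k$ is unramified along $\chi(\ell)$. So $\chi^*$
extends to an embedding of $\Omega$ in the field of germs of meromorphic
functions along $\ell$. Its image is the algebraic closure of $\chi^*K$ in
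that field.

Translation by a generator $t$ of $P$ sends $\chi^*K$ into this image, and
so does translation by $-t$. It therefore induces an automorphism $\tau_t$
of $\Omega$, which lies in $Ug''U\subset G_0$. Equation \eqref{eq.shift}
says that $gU=\tau_tg'U$, which proves a). The elements of $P_W$ are periods
of any non-constant function in $\Omega^W$, which proves b).
\end{proof}

\subsection{Compact subgroups}
We use Trofimov's theorem \cite{Tr}. \emph{A connected, locally finite,
vertex-transitive graph of polynomial growth has a partition into finite
blocks, invariant under all automorphisms, such that the group induced on the
set of blocks has finite point stabilizers.}

Let $H\subset G_0$ be generated by $U$ and a finite symmetric set $S$. Join
$\gamma U$ to $\gamma sU$ for $s\in USU$. This makes $H/U$ a connected,
locally finite graph on which $H$ acts transitively. The abelian group
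$\{t\in P:\tau_t\in H\}$ acts on it with finitely many orbits, so the graph
has polynomial growth.

Let $N$ be the kernel of the action of $H$ on Trofimov's blocks. The closed
subgroup $N\cap U$ has finite index in $U$, and the orbits of $N$ are
finite. So $N$ is compact and open. The group $H/N$ acts faithfully on $X_N$
and preserves $\mu_N$. If it is infinite, Lemma~\ref{lem.auto} proves the
proposition.

\emph{We may therefore assume that every such group $H$ is compact.} Then
every element of $P$ has a non-zero multiple in $P_U$. By
Lemma~\ref{lem.translations}, there is a compact open subgroup
$W_0\supset U$ with $G_0=\tau_PW_0$.

Let $W$ be a compact open subgroup containing $W_0$, and put $n(W)=[W:W_0]$.
Then $W=\tau_{P_W}W_0$, and $P_W=n(W)^{-1}P_{W_0}$ because $P_W$ is cyclic.
So $W$ is determined by $n(W)$, and inclusion corresponds to divisibility.
For two such groups, $WW'=\tau_{P_W+P_{W'}}W_0=W'W$. Hence $WW'$ is a group,
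and
\begin{equation}\label{eq.lcm}
 n(WW')=\operatorname{lcm}(n(W),n(W')),\qquad
 n(W\cap W')=\gcd(n(W),n(W')).
\end{equation}

Fix a compact open subgroup $W$ containing $W_0$, $\theta W_0\theta^{-1}$
and $\theta^{-1}W_0\theta$. Write $\lambda=b_0/a_0$ in lowest terms. Define
\[ V_0=V'_0=W,\qquad V_{j+1}=W\cdot\theta^{-1}V_j\theta,\qquad
   V'_{l+1}=W\cdot\theta V'_l\theta^{-1}. \]
All the factors contain $W_0$, and conjugation by $\theta$ multiplies Haar
measure by $\lambda$. So \eqref{eq.lcm} gives, by induction,
\begin{equation}\label{eq.indices}
 [V_j:W]=a_0^j,\qquad[V'_l:W]=b_0^l.
\end{equation}

\subsection{End of the proof}
\emph{Suppose first that $a_0=1$.} Then $\theta^{-1}W\theta\subset W$. As in
\S\ref{sec.rigid}, we get a map $u\colon X\to X_W\simeq\P^1$ and a rational
map $f$ with $\mu_W=\mu_f$. Choose a point of $O\cap J$ at which $u$ is
unramified, and whose image is a repelling periodic point of $f$. By
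Lemma~\ref{lem.field}, $u\circ\chi$ linearizes an iterate of $f$ at this
point. So it extends to a Poincar\'e function, meromorphic on $\C$. This
function is periodic, because $P_U\neq0$.

By Ritt's theorem \cite{Ri}, a rational map with a periodic Poincar\'e
function is conjugate to a power map, to a Chebyshev polynomial up to sign,
or to a Latt\`es map. So $\mu_W$ pulls back to a multiple of $m_\G$ on a
cover of $X_W$ defined over $k$. Lemma~\ref{lem.auto} applies to this cover.

\emph{Suppose now that $a_0>1$.} Fix $j$ such that $n=a_0^j>6$. Let $l$ be
large, and put $m=b_0^l$ and $Z=V_jV'_l$. By \eqref{eq.lcm} and
\eqref{eq.indices}, $V_j\cap V'_l=W$ and $[Z:W]=nm$. So $X_W$ is the
normalized fibre product of the two maps
\[ A\colon X_{V'_l}\to X_Z\quad\text{and}\quad B\colon X_{V_j}\to X_Z, \]
whose degrees are $n$ and $m$.

Write $g(\cdot)$ for the genus. The map $X_W\to X_{V_j}$ has degree $n$, so
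it has at most $R=2g(X_W)+2n$ branch points. For $z\in X_Z$, let $e(z)$ be
the least common multiple of the ramification indices of $A$ above $z$. Away
from those $R$ points, the ramification index of $B$ at a point above $z$ is
a multiple of $e(z)$, by Abhyankar's lemma. Hurwitz's formula for $B$ now
gives
\[ 2g(X_W)-2\geq2g(X_{V_j})-2\geq m\kappa-R,\qquad
   \kappa=2g(X_Z)-2+\sum_z\Big(1-\frac1{e(z)}\Big). \]
If $\kappa$ is positive, it is at least $1/42$. So $\kappa\leq0$ for large
$l$. This means that the Galois closure of $A$ has genus at most $1$.

Let $\Phi$ be the Galois group of this closure. It is the permutation group
induced by $Z$ on the $n$ cosets $Z/V'_l$. A generator of $P_Z$ acts on them
as an $n$-cycle, and $n>6$. In genus $0$, the group $\Phi$ is therefore
cyclic or dihedral, and the cycle lies in a cyclic subgroup of index at most
$2$. In genus $1$, the cycle is a translation, and the translations have
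index at most $6$ in $\Phi$. A transitive abelian permutation group of
degree $n$ has order $n$. Hence $|\Phi|\leq6n$ in both cases.

The group $V_j$ acts on $V_j/W\simeq Z/V'_l$ through $\Phi$. So the kernel
$N_j$ of this action has index at most $6$ in $W$. The groups $V_j$ increase
with $j$, so the groups $N_j$ decrease, and they are eventually equal to an
open subgroup $N$. Then $\bigcup_jV_j/N$ is an infinite group of
$k$-automorphisms of $X_N$ that preserve $\mu_N$. Lemma~\ref{lem.auto}
completes the proof of Proposition~\ref{prop.laminar}, and of
Theorem~\ref{th.measures}.\qed

\section{Lower bounds for heights}\label{sec.bounds}

\begin{proof}[Proof of Theorem~\ref{th.heights}]
Let $T$ be a similarity of $h$ of ratio $\lambda\neq1$. After exchanging
$p_1$ and $p_2$ if necessary, we have $\lambda>1$. By
Lemma~\ref{lem.unique}, $h$ is a multiple of $h_T$. By
Proposition~\ref{prop.hodge}, all its similarities are similarities of
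$\mu=\mu_T$.

If $\mu$ is smooth or laminar, it is affine, and
Proposition~\ref{prop.affine} gives case a). If $\mu$ is rigid, take $u$ and
$f$ as in Proposition~\ref{prop.rigid}. Every similarity of $\mu$ is then a
similarity of $\hat h_f\circ u$. This applies to $T$, so
$h=c\,\hat h_f\circ u$ by Lemma~\ref{lem.unique}. It follows that $h$ and
$\mu$ have the same similarities, which gives case b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.bogomolov}]
By Proposition~\ref{prop.hodge}, assertion 1) fails if and only if every
component of $T$ is a similarity of $h_T$. Since $a<b$, one of these
components has ratio greater than $1$. So Theorem~\ref{th.heights} applies.
\end{proof}

In case 2), the small points of $T$ are the preimages under $u$ of the small
points of $f$. By the equidistribution theorem of \cite{CL}, their Galois
orbits converge to $u^*\mu_{f,v}/\deg u$ at every place $v$, where
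$\mu_{f,v}$ is the canonical measure of $f$ on the complex or Berkovich
line. Thus the small points of correspondences produce no limit measures
beyond the pull-backs of those of rational maps.

Theorem~\ref{th.heights} also characterizes the two classical heights.

\begin{coro}
Suppose that a height on a curve has two similarities whose ratios are
multiplicatively independent, or one whose ratio is greater than $1$ and not
an integer. Then it falls under case a) of Theorem~\ref{th.heights}. On a
finite cover of the curve, it is a multiple of the pull-back of the Weil
height or of a N\'eron--Tate height.
\end{coro}
\begin{proof}
In case b), every ratio is an integral power of $\deg f$.
\end{proof}

We end with three examples on $\P^1$.

1) Let $f$ have degree $d\geq2$, and let $T$ be the normalization of the
curve $f(y)=f(f(x))$. Its bidegree is $(d,d^2)$, and $h_T=\hat h_f$. The
preperiodic points of $f$ have height zero.

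2) Let $T$ be the normalization of $y^2=x^3$. Then $h_T$ is the Weil height.
There are infinitely many points of height zero, although only $0$ and
$\infty$ have a finite forward orbit. So small points need not be accompanied
by finite forward orbits. In the other direction, a point with finite forward
orbit always has height zero, by \eqref{eq.normalized}. There are thus only
finitely many of them in case 1) of Theorem~\ref{th.bogomolov}.

3) Let $T$ be the curve $y^2=x^3+1$, of bidegree $(2,3)$. Suppose that
$h_T(y)=\frac32h_T(x)$ on $T$. Then $h_T$ is invariant under multiplication
by $-1$ and by a primitive cube root of unity $\zeta$. Write
$h_T(x)=H(x^3)$. The height $H$ is invariant under $w\mapsto-w$. Since
$h_T(y)=\frac32H(y^2-1)$, it is also invariant under
$w\mapsto\zeta^2(w+1)-1$. The commutator of these two maps is a non-trivial
translation, which contradicts Northcott's theorem. By
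Proposition~\ref{prop.hodge}, $\bar L^2>0$: the normalized height of $\P^1$
is positive, and so is the essential minimum of $h_T$.

\end{document}
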